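# The stability threshold Re⁻¹ for three-dimensional compressible Couette flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Couette flow for the isentropic compressible Navier–Stokes equations on $\mathbb T\times\mathbb R\times\mathbb T$ is nonlinearly stable under Sobolev perturbations of size $c\,\mathrm{Re}^{-1}$, at any fixed Mach number. The best previous result required size $c\,\mathrm{Re}^{-3/2}$. The exponent 1 is optimal for closeness to Couette flow uniformly in the Reynolds number.

## 1. Introduction

Consider
$$\partial_t\rho+\operatorname{div}(\rho V)=0,\qquad \partial_tV+V\cdot\nabla V+\nabla \mathsf H(\rho)=\nu\rho^{-1}\mathbb LV \tag{1.1}$$
for $(x,y,z)\in\mathbb T\times\mathbb R\times\mathbb T$. Here $\nu=\mathrm{Re}^{-1}$, $\mathbb L=\Delta+(\beta-1)\nabla\operatorname{div}$ with $\beta>0$ fixed, $\mathsf H'=P'/\rho$ and $\mathsf H(1)=0$. The pressure $P$ is smooth, with $P'(1)=1$. The two periods are arbitrary but fixed, so rescaling covers every fixed Mach number.

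Write $\rho=1+b$, $V=ye_1+w$ and $q=(b,w)$. Let $g_0$ be the $x$-average of $g$, and $g_{\ne}=g-g_0$. The transition threshold problem [TTRD] asks for the smallest exponent $\gamma_*$ such that perturbations of size $o(\nu^{\gamma_*})$ stay close to Couette flow.

**Previous results.** For incompressible flow in three dimensions, Bedrossian, Germain and Masmoudi obtained the exponent 1 in Gevrey classes [BGM2] and $3/2$ in Sobolev spaces [BGM1]. Wei and Zhang [WZ] reached 1 in $H^2$.

For compressible flow, the linear theory is due to Antonelli, Dolce and Marcati [ADM] in two dimensions and to Zeng, Zhang and Zi [ZZZ] in three. The latter paper raises the nonlinear threshold problem. In two dimensions, Huang, Li and Xu [HLX] obtained $11/3$, and M. Li, C. Wang and Zhifei Zhang [LWZ] obtained 1. In three dimensions the best result I know is the exponent $3/2$ of R. Li, F. Wang, L. Xu and Zeren Zhang [LWXZ], for $H^5$ data with additional $L^1$ and antiderivative conditions. Their restriction comes from the interaction of growing sound waves with the streak produced by lift-up.

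**Theorem 1.** There are an absolute integer $N$ and constants $c_0,\nu_0,C>0$, depending only on $\beta$, $P$ and the periods, with the following property. If $0<\nu\le\nu_0$ and
$$\varepsilon:=\|q(0)\|_{H^N}\le c_0\nu,$$
then (1.1) has a unique global solution $q\in C([0,\infty);H^N)$. For all $t\ge0$,
$$\|(b,w^2,w^3)_0\|_{H^3}\le C\varepsilon,\qquad \|\nabla w^1_0\|_{H^3}\le C\varepsilon\min(\langle t\rangle,\nu^{-1}),$$
and, with norms in $L^2\cap L^\infty$,
$$\|(w^1,w^3)_{\ne}\|+\langle t\rangle^{-1/2}\|(b,w^2)_{\ne}\|+\langle t\rangle^{-3/2}\|\nabla q_{\ne}\|\le C\varepsilon e^{-\nu^{1/3}t/2}.$$
Moreover, $\|(b,w^2,w^3,\nabla q)\|_{L^\infty}\to0$ as $t\to\infty$.

**Theorem 2.** There is $c>0$ such that, for all $\nu\le\nu_0$ and $0<\varepsilon\le c_0\nu$, some datum with $\|q(0)\|_{H^N}=\varepsilon$ gives $\sup_t\|\partial_zw^1\|_{L^\infty}\ge c\,\varepsilon/\nu$.

Thus the supremum of $\|\nabla q\|_{L^\infty}$ over all times and all data of size at most $\varepsilon(\nu)$ tends to zero with $\nu$ if and only if $\varepsilon=o(\nu)$. This is the sense in which the exponent is optimal. I do not claim that larger data become turbulent.

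The index $N$ is large and is not optimized. No localization in $y$ beyond $H^N$ is assumed. Accordingly, as in [LWZ], the $(x,z)$-average of $w^1$ is controlled uniformly in time only through its gradient.

**Method.** The main step is a linear estimate around a time-dependent streak whose size is independent of $\nu$ (§2). It controls the vorticity without the $\nu^{-1/6}$ loss suffered by sound waves. A quadratic normal form then removes the interaction of sound with vorticity (§4). We apply the resulting stability estimate twice: to an approximate solution up to time $O(\nu^{-1/3}|\log\nu|)$ (§5), and afterwards to the $x$-average of the solution (§6).

Several tools are borrowed. Straightening the streak and using $v\cdot\nabla U$ as an unknown follow [BGM1, WZ]. The bounded multipliers follow [BGM1, ADM, ZZZ], and the acoustic weight follows [ADM]. For Couette flow itself, the first step of §2.3 gives the good unknown of [ZZZ]. I also use the cross terms of [MN], normal forms in the spirit of [S], and high-order approximate solutions in the spirit of [G].

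**Notation.** From now on $\|\cdot\|$ is the $L^2$ norm, $\mathbb P$ is the Leray projector, and
$$T=\nu^{-1/3},\qquad |f|_s=\|(1-\nu\Delta)^{s/2}f\|.$$
Implicit constants are independent of $\nu$, $\varepsilon$, time and the small parameter $\delta$ below. For $U=U(t,y,z)$ put $D=\partial_t+U\partial_x$, $L=D-\nu\Delta$, and
$$\mathcal L_U(p,u)=\big(Dp+\operatorname{div}u,\ Du+(u\cdot\nabla U)e_1+\nabla p-\nu\mathbb Lu\big).$$
System (1.1) is $\mathcal N(q):=\mathcal L_yq-\mathcal Q(q)=0$, where
$$\mathcal Q(q)=\big(-\operatorname{div}(bw),\ -w\cdot\nabla w-\nabla(\mathsf H(\rho)-b)+\nu(\rho^{-1}-1)\mathbb Lw\big).$$
The standard local theory for hyperbolic–parabolic systems applies in the coordinates $(x-ty,y,z)$. It gives a unique $H^N$ solution, which continues while $\|q\|_{H^3}$ stays bounded and $\|b\|_\infty\le1/2$. We therefore prove a priori estimates for regular functions.

## 2. The linear estimate around a streak

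Let $I=[t_0,t_1]$, and let $U-y\in C^1(I;H^M)$ satisfy
$$\|\nabla U-e_2\|_{H^M}+\nu^{-1}\|\partial_tU\|_{H^M}\le\delta. \tag{2.1}$$
For $f=(p,u)$ and $\mathbf F=(F^0,F)$ define
$$\begin{aligned}
\|f\|_{\mathcal X}&=\nu\|\operatorname{curl}u\|+\nu^{2/3}\big(\|\operatorname{curl}u\|_{H^{-1}}+\|f\|_{H^{-1}}\big)+\nu^{5/6}\|f\|,\\
\|\mathbf F\|_{\mathcal Y}&=\|\mathbf F\|_{H^{-1}}+\|\operatorname{curl}F\|_{H^{-1}}+\nu\|\mathbf F\|.
\end{aligned}$$
Note that $\|\mathbb PF\|\lesssim\|\mathbf F\|_{\mathcal Y}$. For $\sigma=\pm1$ put $[\varphi]^2=\int_Ie^{2\sigma(t-t_0)/T}\varphi(t)^2dt$.

**Proposition 3.** Let $M$ be a sufficiently large absolute integer, $\delta$ sufficiently small and $\nu\le1$. Suppose $\mathcal L_Uf=\mathbf F$. If $\sigma=-1$, or if $\sigma=1$ and $f_0=0$, then
$$[\|f\|_{\mathcal X}]\lesssim \mathcal R:=|f(t_0)|_1+[\|\mathbf F\|_{\mathcal Y}]+\nu[|f|_2].$$

In the proof we absorb the exponential into $f$ and $\mathbf F$. This replaces $D$ by $D-\sigma/T$, which has the same commutators; we keep the letters $D$ and $L$. Write $\|\cdot\|_*$ for the $L^2(I;L^2)$ norm.

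The Fourier modes in $x$ decouple. In §§2.1–2.4 we fix $\partial_x=ik$ with $k>0$, so $k\gtrsim1$. Negative $k$ follows by conjugation. All estimates are uniform in $k$.

### 2.1 Calculus

Let $\xi=(\eta,l)$ be dual to $(y,z)$, and put
$$r=(k^2+\eta^2+l^2)^{1/2},\qquad \kappa=(k^2+l^2)^{1/2}.$$
Functions of $\xi$ act as Fourier multipliers. Every weight $m>0$ below satisfies $m(\xi)\le C\langle\xi-\xi'\rangle^Cm(\xi')$, uniformly in $k$ and $\nu$.

We write $B=O(m)$ if
$$|\widehat{Bg}|\le m\,\big(C|\hat g|+\delta\,\varrho*|\hat g|\big),$$
where $\varrho\ge0$ has sufficiently many bounded $L^1$ moments. We write $B=O_\delta(m)$ if the first term is absent. These bounds multiply under composition. By Young's inequality, $\|m'Bg\|\lesssim\|m'mg\|$, with an extra factor $\delta$ in the second case.

Multiplication by $\nabla U-e_2$ or one of its derivatives is $O_\delta(1)$, and multiplication by $\partial_tU$ or one of its derivatives is $O_\delta(\nu)$. Only finitely many weights and compositions occur, and this determines $M$.

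The Fourier kernel of $[U-y,s]$ is $\widehat{(U-y)}(\xi-\xi')\,(s(\xi')-s(\xi))$. Taylor's formula therefore gives
$$\begin{aligned}
[D,s]&=-k\partial_\eta s+O_\delta(km)&&\text{if }|\nabla s|\le m,\\
[D,s]&=-k\nabla_{y,z}U\cdot(\nabla_\xi s)+O_\delta(km)&&\text{if }|\nabla^2s|\le m.
\end{aligned}\tag{2.2}$$

The basic damping rate is
$$\gamma=(k/r)^{3/2}+T^{-1}+\nu r^2,\qquad\text{so that}\qquad \gamma\gtrsim kr^{-3/2}+\nu^{2/3}r. \tag{2.3}$$
Set
$$\tau=\langle\eta/k\rangle^{-3/2}+T^{-1}\langle\eta/(kT)\rangle^{-2},\qquad \mu=\exp\Big(\frac{K_0}k\int_0^\eta\tau\Big).$$
Then $\mu^{\pm1}\le C(K_0)$ and $k\partial_\eta\mu=K_0\tau\mu$. For $K_0$ large,
$$\tfrac12K_0\tau+\tfrac12\min(1,\beta)\nu r^2-T^{-1}\gtrsim\tau+\gamma. \tag{2.4}$$
Indeed, with $s=\eta/(kT)$ we have $\nu r^2\gtrsim s^2/T$, and $\inf_s(K_0\langle s\rangle^{-2}+cs^2)\to\infty$ as $K_0\to\infty$.

### 2.2 The incompressible part

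For divergence-free $v$ let $h=v\cdot\nabla U$ and $\mathcal Kv=\mathbb P(Lv+he_1)$.

**Lemma 4.** Suppose $\mathcal Kv=R+\nabla U\times\nabla\psi$. Put
$$I_1=\|rv(t_0)\|+\|\gamma^{-1/2}rR\|_*,\qquad I_2=\|\gamma^{-1/2}r\psi\|_*.$$
Then
$$\|\gamma^{1/2}v\|_*\lesssim I_1+I_2,\qquad \|\gamma^{1/2}rh\|_*\lesssim I_1+\delta I_2.$$

*Proof.* We use the coordinates $Y=U(t,y,z)$, $Z=z$, and take Fourier transforms in these coordinates. The norms in the statement change only by bounded factors. This is because $\gamma^{1/2}r^s$ defines a sum of three Sobolev norms, and $\gamma^{-1/2}r$ defines the dual of such a norm.

The calculus of §2.1 still applies. We have $\Delta=-r^2+O_\delta(r^2)$, hence $\Delta^{-1}=O(r^{-2})$ by a Neumann series. Also
$$L=L_0+O_\delta(\nu r^2),\qquad L_0=\partial_t-k\partial_\eta+\nu r^2-\sigma/T.$$

Define
$$W=W[v]=\Delta h,\qquad g=g[v]=\partial_Zv^1-ik\big(v^3-(U_z/U_y)v^2\big).$$
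Incompressibility reads $\partial_Yh+ikv^1+\partial_Zv^3=O_\delta(1)v$. Moreover $h=v^2+O_\delta(1)v$ and $g=\partial_Zv^1-ikv^3+O_\delta(k)v$. Solving for $v^1,v^3$ gives, for any divergence-free field and any of our weights,
$$\|mv\|\approx\|m(\kappa r)^{-1}W\|+\|m\kappa^{-1}g\|. \tag{2.5}$$

Write the equation as $Lv+he_1+\nabla\pi=R+\nabla U\times\nabla\psi$, where $\Delta\pi=-2ikh$. Take the scalar product with $\nabla U$ and apply $\Delta$. The term $2ik\nabla U\cdot\nabla h$ from $[\Delta,D]h$ cancels $\nabla U\cdot\nabla\Delta\pi$.

Next apply $g[\cdot]$, which annihilates gradients and commutes with multiplication by $U$. Since $\nabla U\times\nabla\psi=(U_y\partial_Z,\,ikU_z,\,-ikU_y)\psi$, the two computations give
$$\begin{aligned}
L_0W&=W[R]+O_\delta(kr^{-2}+\nu r^2)W+O_\delta(\nu r^3)v,\\
L_0g&=-\partial_Zh+g[R]+O(\kappa^2)\psi+O_\delta(\nu r^2)g+O_\delta(\nu r^2)v.
\end{aligned}\tag{2.6}$$

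The following weights accommodate both the lift-up term $\partial_Zh$ and the viscous coupling $\nu r^3v$. Let $\eta_\pm=\max(\pm\eta,0)$, and put
$$d(\eta,l)=\Big(\kappa r+\frac{r^3}{r+T}\Big)^{1/2},\qquad m_1=\frac1{d(\eta_-,l)},\qquad m_2=\frac{d(\eta_+,l)}{\kappa^2},$$
$$\gamma_1=\gamma+\frac{k(\kappa+\eta_-)}{r^2},\qquad \gamma_2=\gamma+\frac{k(\kappa+\eta_+)}{r^2}.$$
Since $\kappa\le d\le2r$ and $d(0,l)\approx\kappa$,
$$r^{-1}\lesssim m_1\le\kappa^{-1},\qquad \kappa^{-1}\le m_2\lesssim r\kappa^{-2},\qquad m_2/m_1\approx d/\kappa. \tag{2.7}$$

One of $\gamma_1,\gamma_2$ is at least $k/r$, and both are at least $T^{-1}+k\kappa r^{-2}$. Hence
$$\frac{d^2}{r^4}\le\frac\kappa{r^3}+\frac1{rT}\lesssim\gamma_1\gamma_2,\qquad
\frac{\nu^2r^6}{d^2}\le\nu r^2(\nu r^2+\nu^{2/3}r)\lesssim\gamma_1\gamma_2. \tag{2.8}$$
Finally, $r\partial_r\log d\ge1/2$, so $k\partial_\eta\log m_1\ge k\eta_-/(2r^2)$ and $k\partial_\eta\log m_2\ge k\eta_+/(2r^2)$.

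The energy estimate for $L_0$ with multiplier $m_j\mu e^{\arctan(\eta/\kappa)}$, together with (2.4), yields
$$\|m_j\gamma_j^{1/2}\varphi\|_*\lesssim\|m_j\varphi(t_0)\|+\|m_j\gamma_j^{-1/2}L_0\varphi\|_*.$$
Apply this to $E_1=\|m_1\gamma_1^{1/2}W\|_*$ and $E_2=\|m_2\gamma_2^{1/2}g\|_*$, using (2.5) to replace $v$ by $W$ and $g$ in (2.6).

By (2.5) and (2.7), the data and $R$ contribute $I_1$, and $\psi$ contributes $I_2$. The term $\partial_Zh$ contributes
$$\|m_1\gamma_2^{-1/2}dr^{-2}W\|_*\lesssim E_1.$$
The $g$-part of $O_\delta(\nu r^3)v$ contributes
$$\delta\|m_2\gamma_1^{-1/2}\nu r^3d^{-1}g\|_*\lesssim\delta E_2.$$
Both bounds use (2.8). In the variables $m_1W$ and $m_2g$, all remaining coefficients are $\lesssim\delta\gamma$. Thus
$$E_1\lesssim I_1+\delta(E_1+E_2),\qquad E_2\lesssim I_1+I_2+E_1+\delta E_2.$$
For small $\delta$ the lemma follows from (2.5) and (2.7). ∎

### 2.3 Separating vorticity from sound

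Write $u=v+\nabla\phi$ with $v=\mathbb Pu$, and put $A=(p,\nabla\phi)$. Since $D\nabla\phi=\nabla D\phi-ik\phi\nabla U$, the system becomes
$$\begin{aligned}
Dp&=-\Delta\phi+F^0,\\
D\phi&=-p+\beta\nu\Delta\phi+\Delta^{-1}\big(-2ikh+ik\phi\,\Delta U+\operatorname{div}F\big),\\
\mathcal Kv&=\mathbb P(\Phi_0+F),\qquad \Phi_0=ik\phi\nabla U-(\nabla U\cdot\nabla\phi)e_1.
\end{aligned}\tag{2.9}$$

Let $\mathcal S^j$ consist of finite sums of compositions, of total order at most $j$, of the following operators: $ik,\partial_y,\partial_z$ (order 1), $\Delta^{-1}$ (order $-2$), and multiplication by $\partial^\alpha(U-y)$ with $|\alpha|\ge1$ (order 0). Let $\mathcal A^j$ consist of the vector expressions $B_1p+B_2\phi$ with $B_1\in\mathcal S^j$ and $B_2\in\mathcal S^{j+1}$. A subscript $\delta$ means that every term contains a multiplication.

Elements of $\mathcal A^j$ are $O(r^j)A$, and elements of $\mathcal A^j_\delta$ are $O_\delta(r^j)A$. Checking the generators shows that $[ikU,\mathcal S^j]\subset\mathcal S^j$ and $[\partial_t,\mathcal S^j]=O(\nu r^j)$. Also $\mathcal K\mathbb P=\mathbb P(L+B)$ for some $B\in\mathcal S^0$.

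For $\Phi=B_1p+B_2\phi\in\mathcal A^j$ define
$$\Phi^\dagger=-B_1\phi-B_2\Delta^{-1}p\in\mathcal A^{j-1}.$$
The first two equations of (2.9) give
$$\mathcal K\mathbb P\Phi^\dagger=\mathbb P\big(\Phi+\Phi'+\nu\Phi''+2ikB_1\Delta^{-1}h\big)+O(\nu r^{j-1})A+O(r^{j-1})\mathbf F, \tag{2.10}$$
with $\Phi'\in\mathcal A^{j-1}$ and $\Phi''\in\mathcal A^{j+1}$. If $\Phi\in\mathcal A^j_\delta$, then $\Phi'\in\mathcal A_\delta^{j-1}$. So subtracting $\mathbb P\Phi^\dagger$ from $v$ removes a source $\mathbb P\Phi$, at the cost of the other terms in (2.10).

First remove $\Phi_0\in\mathcal A^0$, for which $B_1=0$. The terms of $\mathbb P\Phi_0'$ without a multiplication are found by setting $U=y$. In that case $\Phi_0^\dagger=(-i\eta,ik,0)r^{-2}p$ is divergence free, and (2.2) gives
$$\mathbb P\Phi_0'=2ikr^{-4}\,\mathbb P(\kappa^2,k\eta,0)\,p=2ikl\,r^{-4}(l,0,-k)\,p.$$
Consequently, for general $U$,
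$$-\mathbb P\Phi_0'\in\nabla U\times\nabla\psi+\mathbb P\mathcal A_\delta^{-1},\qquad \psi=-2kl\,r^{-4}p.$$

Now apply (2.10) twice to reduce the $\mathcal A_\delta^{-1}$ term to $\mathcal A_\delta^{-3}$, and once to remove $\nu\Phi_0''\in\nu\mathcal A^1$. We obtain a divergence-free field
$$\tilde v=v+O(r^{-1}+\nu)A \tag{2.11}$$
such that $\mathcal K\tilde v=\nabla U\times\nabla\psi+R$, where
$$R=O_\delta(r^{-3})A+O_\delta(kr^{-3})h+O(\nu+\nu^2r^2)f+O(r^{-1}+\nu)\mathbf F+\mathbb PF. \tag{2.12}$$

Put $\tilde h=\tilde v\cdot\nabla U$ and
$$\mathsf a=\|\gamma^{1/2}r^{-1/2}A\|_*,\qquad \mathsf h=\|\gamma^{1/2}r\tilde h\|_*,\qquad \mathsf e=\nu^{-1/2}\mathcal R.$$
By (2.3), (2.11) and $\gamma^{-1/2}r\le\nu^{-1/2}$, the quantities in Lemma 4 satisfy $I_1\lesssim\mathsf e+\delta(\mathsf a+\mathsf h)$ and $I_2\lesssim\mathsf a$. Therefore
$$\mathsf h\lesssim\mathsf e+\delta\mathsf a,\qquad \|\gamma^{1/2}\tilde v\|_*\lesssim\mathsf e+\mathsf a. \tag{2.13}$$

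### 2.4 The acoustic part

In the original coordinates set
$$a=\binom{r^{-1/2}p}{r^{1/2}\phi},\quad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad \mathsf C=\nabla_{y,z}U\cdot\frac{k\xi}{2r^2}.$$
By (2.2), $[D,r^{\mp1/2}]r^{\pm1/2}=\pm\mathsf C+O_\delta(kr^{-2})$. So (2.9) and (2.11) give
$$Da=\big(rJ-\tfrac\beta2\nu r^2\big)a+\big(\mathsf C+\tfrac\beta2\nu r^2\big)\Sigma a+O(kr^{-2}+\nu)a+e,$$
where $e=O(kr^{-3/2})\tilde h+O(r^{-1/2})\mathbf F$.

Define
$$\tilde a=a+\mathsf B\Sigma Ja,\qquad \mathsf B=\tfrac12\mathsf C(1+r)^{-1}+\tfrac\beta4\nu r.$$
Both $\mathsf B$ and $[D,\mathsf B]$ are $O(kr^{-2}+\nu r)$, and
$$\mathsf Br+r\mathsf B=\mathsf C+\tfrac\beta2\nu r^2+O(kr^{-2}).$$
Since $J\Sigma J=\Sigma$ and $J^2=-1$, the term containing $\Sigma$ cancels:
$$D\tilde a=\big(rJ-\tfrac\beta2\nu r^2\big)\tilde a+O(kr^{-2})a+O(\nu r+\nu^2r^3)a+O(1+\nu r)e. \tag{2.14}$$

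The operator $\frac12\mathsf C(1+r)^{-1}$ is a multiplier bounded by $1/8$, plus $O_\delta(1)$. Hence, for $m=\gamma^{1/2}$ or $m=\tau^{1/2}\mu$, and for $\delta$ small depending on $K_0$,
$$\|ma\|\le2\|m\tilde a\|+C\nu\|mra\|. \tag{2.15}$$

Take the energy estimate of (2.14) for $\mu\tilde a$. The operator $rJ$ is skew-adjoint and commutes with $\mu$. By (2.2), $[D,\mu]=-K_0\tau\mu+C(K_0)O_\delta(\tau)$. Since $kr^{-2}\lesssim\tau$, the term $O(kr^{-2})a$ contributes at most
$$(C+C(K_0)\delta)\,\|\tau^{1/2}\mu a\|\,\|\tau^{1/2}\mu\tilde a\|,$$
with $C$ independent of $K_0$. Choose $K_0$ large and then $\delta$ small. Using (2.4) and (2.15), we obtain
$$\mathsf a\lesssim\|f(t_0)\|_{H^1}+\nu^{1/2}\|(1+\nu r^2)a\|_*+\|\gamma^{-1/2}(1+\nu r)e\|_*\lesssim\mathsf e+\mathsf h.$$

With (2.13) and (2.11), this gives $\mathsf a+\|\gamma^{1/2}v\|_*\lesssim\mathsf e$. Finally, (2.3) implies
$$\|f\|_{\mathcal X}\lesssim\nu^{1/2}\big(\|\gamma^{1/2}v\|+\|\gamma^{1/2}r^{-1/2}A\|\big).$$
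This proves Proposition 3 for $k\neq0$.

### 2.5 The zero mode

Here $\sigma=-1$. Put $r=|\xi|$ and $\gamma=T^{-1}+\nu r^2$, so that $L=\partial_t+\gamma$. Write $u=u^1e_1+v^\perp+\nabla\phi$, with $v^\perp$ transverse and divergence free. Since $Lv^\perp=(\mathbb PF)^\perp$, we have $\|\gamma v^\perp\|_*\lesssim\mathcal R$.

For $a=(p,r\phi)$ and $\tilde a=a+\frac\beta4\nu r\Sigma Ja$, the computation above gives
$$\big(\partial_t+T^{-1}+\tfrac\beta2\nu r^2-rJ\big)\tilde a=O(\nu^2r^3)a+O(1+\nu r)\mathbf F,$$
now with Fourier multipliers only. The energy estimate at each frequency yields $\|\gamma\langle r\rangle^{-1}a\|_*\lesssim\mathcal R$. In particular, $\nu^{2/3}\|A\|_*\lesssim\mathcal R$.

Let $\zeta=\nabla(1-\Delta)^{-1}p$. Then
$$L(u^1+\zeta\cdot\nabla U)=F^1-\big(v^\perp+(1-\Delta)^{-1}\nabla(\phi-F^0)\big)\cdot\nabla U+\zeta\cdot\nabla\partial_tU-\nu\Delta(\zeta\cdot\nabla U).$$
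We have $\nu^{1/2}\gamma^{-1/2}\le\min(T^{-1},r^{-1})$ and $\|\zeta\|_{H^1}\lesssim\|p\|$. The heat energy estimate and the preceding bounds therefore give $\nu^{1/2}\|\gamma^{1/2}u^1\|_*\lesssim\mathcal R$. These bounds control $\|f\|_{\mathcal X}$, and Proposition 3 follows. ∎

## 3. High frequencies

Above frequency $\nu^{-1/2}$, dissipation dominates the shear.

**Lemma 5.** Let $s\ge1$ be an integer, $\mathcal D=\partial_t+V\cdot\nabla$ and $\|\nabla V\|_\infty\lesssim1$. Suppose $f=(p,u)$ solves
$$(\mathcal Dp+\operatorname{div}u,\ \mathcal Du+\nabla p-\nu\mathbb Lu)=(G^0,G)+S,$$
where
$$\sum_{|\alpha|\le s}\nu^{|\alpha|/2}\|[\partial^\alpha,V\cdot\nabla]f\|+|G^0|_s+|G|_{s-1}\lesssim|f|_s+\nu^{1/6}|u|_{s+1}. \tag{3.1}$$
For small $\nu$ there is an energy $\mathcal E\approx|f|_s^2$ with
$$\mathcal E'+\mathcal E\lesssim\|f\|^2+|S|_s^2.$$
If $f_0=0$ and $S$ is independent of $x$, the term $|S|_s^2$ can be omitted.

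*Proof.* Put $f_\alpha=\nu^{|\alpha|/2}\partial^\alpha f$ and
$$E=\sum_{|\alpha|\le s}\|f_\alpha\|^2,\qquad \mathcal C=\nu\sum_{|\alpha|<s}\langle u_\alpha,\nabla p_\alpha\rangle=O(\nu^{1/2}E).$$
Differentiate these quantities, integrating by parts once in the top-order terms containing $G$. We get
$$\begin{aligned}
E'+c|u|_{s+1}^2&\le C(|f|_s^2+|S|_s^2),\\
\mathcal C'+c|p|_s^2&\le C(|u|_s^2+\|p\|^2)+C\nu^{1/2}\big(|f|_s^2+|u|_{s+1}^2+|S|_s^2\big).
\end{aligned}$$
Take $\mathcal E=E+K_1\mathcal C$ with $K_1$ large, and interpolate $|u|_s$ between $\|u\|$ and $|u|_{s+1}$. Under the last hypothesis, $S$ is orthogonal to every derivative of $f$. ∎

**Corollary 6.** If a solution with $\|q(0)\|_{H^{2M+8}}\le\varepsilon$ satisfies
$$\|b\|_\infty\le\nu^{2/3},\qquad \|\nabla q\|_\infty\le1,\qquad \|\nabla q\|\le\varepsilon\nu^{-2} \tag{3.2}$$
on $[0,t]$, and $\nu$ is small, then $\|\nabla q(t)\|_{H^{2M+7}}\le\varepsilon\nu^{-M-6}$.

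*Proof.* Apply Lemma 5 with $s=2M+7$ to the three derivatives $\partial_jq$ together. Here $S=0$ and
$$(G^0,G)=-\partial_jV\cdot\nabla q-\partial_j\big(b\operatorname{div}w,\ w^2e_1+\nabla(\mathsf H(\rho)-b)-\nu(\rho^{-1}-1)\mathbb Lw\big).$$
Use the Moser inequality
$$\|\nabla^ig\,\nabla^{j}g'\|\lesssim\|g\|_\infty\|\nabla^{i+j}g'\|+\|g'\|_\infty\|\nabla^{i+j}g\|,$$
taking each factor to be $\nabla q$ or a function of $b$. Every term that loses $\nu^{-1/2}$ carries a factor $\|b\|_\infty$, so (3.1) holds. Hence $|\nabla q|_s\lesssim\varepsilon\nu^{-2}$, which gives the claim. ∎

## 4. Stability of a background containing sound waves

Call $\bar q=(\bar b,(U-y)e_1+\bar u)$ *admissible* on $I$ if $U$ satisfies (2.1) and there are vector fields $\bar\zeta,\bar\omega$ such that, pointwise,
$$\begin{gathered}
|\nabla^j(\bar b,\bar u,\nabla\bar\zeta)|\le\delta\nu^{5/6}T^j,\qquad |\nabla^j\bar\omega|\le\delta\nu^{2/3}T^j\qquad(0\le j\le4),\\
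|\bar\zeta|+|\bar u-L\bar\zeta|\le\delta\nu,\qquad |\operatorname{curl}\bar u-\bar\omega|\le\delta\nu^{5/6},\qquad |L\bar\omega|\le\delta\nu^{2/3}.
\end{gathered}\tag{4.1}$$
Thus $\bar u$ may be much larger than $\nu$, provided that its displacement $\bar\zeta$ is not.

**Proposition 7.** Let $\delta$ be sufficiently small and $\nu^{1/6}\le\delta$. Suppose $\bar q$ is admissible and $\|f\|_{H^3}\le\nu^2$ on $I$. Put $S=\mathcal N(\bar q+f)-\mathcal N(\bar q)$. Then, with $\sigma=-1$,
$$\sup_Ie^{\sigma(t-t_0)/T}|f(t)|_3\lesssim\nu^{-5/6}\big(|f(t_0)|_3+[|S|_3]\big). \tag{4.2}$$
If $\bar q$ and $S$ are independent of $x$, $\bar\zeta=\bar\omega=0$ and $f_0=0$, then (4.2) holds with $\sigma=1$ and without $S$.

*Proof.* Write $f=(p,u)$ and $\omega=\operatorname{curl}u$. Let $(\bar\rho,\bar V)$ and $(\rho,V)$ be the full states corresponding to $\bar q$ and $\bar q+f$. Set
$$\mathcal Z=\|f\|_{\mathcal X}+\nu^{5/6}|f|_3,\qquad \mathcal I=|f(t_0)|_3+[|S|_3].$$
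We estimate products using (4.1), $\nu^{1/2}T\le1$, and $|gg'|_s\lesssim\|g\|_{H^3}|g'|_s$ for $0\le s\le3$.

*Step 1: high frequencies.* The difference $f$ solves the system of Lemma 5 with
$$\begin{aligned}
G^0&=-(\rho-1)\operatorname{div}u-u\cdot\nabla\bar b-p\operatorname{div}\bar u,\\
G&=-u\cdot\nabla\bar V-\nabla\pi_1+F_1,
\end{aligned}$$
where
$$\pi_1=\mathsf H(\rho)-\mathsf H(\bar\rho)-p,\qquad F_1=\nu(\rho^{-1}-1)\mathbb Lu+\nu(\rho^{-1}-\bar\rho^{-1})\mathbb L\bar V.$$
The commutators are $\lesssim|f|_3$, and $|G^0|_3+|G|_2\lesssim|f|_3+\nu^{1/3}|u|_4$. So Lemma 5 applies with $s=3$ and gives
$$\sup_Ie^{\sigma(t-t_0)/T}|f|_3+[|f|_3]\lesssim\mathcal I+[\|f\|]. \tag{4.3}$$
In particular, $[\mathcal Z]\lesssim\mathcal I+[\|f\|_{\mathcal X}]$.

*Step 2: the forcing.* We have
$$\bar u\cdot\nabla u+u\cdot\nabla\bar u=\nabla(\bar u\cdot u)+Q,\qquad Q=\omega\times\bar u+\operatorname{curl}\bar u\times u.$$
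Hence
$$\mathbf F:=\mathcal L_Uf=S-(0,Q)+(\operatorname{div}G_2,\ \nabla\pi_2+F_2),$$
where $G_2=-p\bar u-(\rho-1)u$, $\pi_2=-\pi_1-\bar u\cdot u$ and $F_2=F_1-u\cdot\nabla u$. These satisfy
$$|(G_2,\pi_2)|_2+|F_2|_1\lesssim\delta\nu^{5/6}|f|_3.$$
For arbitrary $G,\pi,F$,
$$\|(\operatorname{div}G,\nabla\pi+F)\|_{\mathcal Y}\lesssim\|(G,\pi,F)\|+\nu^{1/2}|(G,\pi)|_1. \tag{4.4}$$
Also $|Q|_1\lesssim\nu^{1/3}|f|_2$. It follows that
$$\|\mathbf F-S+(0,Q)\|_{\mathcal Y}\lesssim\delta\mathcal Z,\qquad \|F^0\|_{H^{-1}}+\nu\|\mathbf F\|_{H^1}\lesssim\mathcal Z':=\mathcal Z+|S|_1. \tag{4.5}$$

*Step 3: removing $Q$.* Define
$$\zeta=\nabla(1-\Delta)^{-1}p,\qquad \Omega=\nabla U\times e_1,\qquad \omega^\flat=\omega+\operatorname{curl}(\Omega\times\zeta).$$
The density equation gives
$$u-D\zeta=(1-\Delta)^{-1}(u+\operatorname{curl}\omega-\nabla F^0)-[D,\nabla(1-\Delta)^{-1}]p,$$
and the commutator has order $-1$. Thus (4.5) implies
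$$\nu^{2/3}\|u-D\zeta\|+\nu\|u-D\zeta\|_{H^1}\lesssim\mathcal Z'. \tag{4.6}$$

The vorticity equation is
$$L\omega=(\omega\cdot\nabla U)e_1-\operatorname{curl}(\Omega\times u)+\operatorname{curl}F. \tag{4.7}$$
In the equation for $\omega^\flat$, the field $u$ is replaced by $u-D\zeta$. The additional commutator and viscous terms have norm $\lesssim|f|_2$. Consequently
$$\nu\|L\omega^\flat\|\lesssim\mathcal Z',\qquad \nu\|\omega^\flat\|+\nu^{2/3}\|\zeta\|+\nu^{5/6}\|\omega^\flat-\omega\|\lesssim\mathcal Z. \tag{4.8}$$

Now put $\Gamma=\omega^\flat\times\bar\zeta+\bar\omega\times\zeta$. Then
$$\begin{aligned}
L\Gamma-Q={}&L\omega^\flat\times\bar\zeta+\omega^\flat\times(L\bar\zeta-\bar u)+(\omega^\flat-\omega)\times\bar u\\
&+L\bar\omega\times\zeta+\bar\omega\times(D\zeta-u)+(\bar\omega-\operatorname{curl}\bar u)\times u\\
&-\nu\,\bar\omega\times\Delta\zeta-2\nu\sum_j\big(\partial_j\omega^\flat\times\partial_j\bar\zeta+\partial_j\bar\omega\times\partial_j\zeta\big).
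\end{aligned}$$
By (4.1), (4.6) and (4.8), each term in the first two lines has norm $\lesssim\delta\mathcal Z'$. The last line has norm $\lesssim\delta\nu^{5/6}|f|_2$. Together with direct estimates of $\Gamma$, this gives
$$\|L\Gamma-Q\|+\|\Gamma\|\lesssim\delta\mathcal Z',\qquad |\Gamma|_2\lesssim\nu^{1/2}|f|_3.$$

*Step 4: conclusion.* We have
$$\mathcal L_U(0,\Gamma)=\big(\operatorname{div}\Gamma,\ L\Gamma+(\Gamma\cdot\nabla U)e_1-(\beta-1)\nu\nabla\operatorname{div}\Gamma\big).$$
By (4.4) and (4.5), $f^\sharp=f+(0,\Gamma)$ satisfies $\|\mathcal L_Uf^\sharp\|_{\mathcal Y}\lesssim\delta\mathcal Z+|S|_1$. Also $\|f^\sharp-f\|_{\mathcal X}\lesssim\nu|f|_3\le\delta\mathcal Z$.

Proposition 3 now gives $[\|f\|_{\mathcal X}]\lesssim\mathcal I+\delta[\mathcal Z]$. By Step 1, $[\mathcal Z]\lesssim\mathcal I$, and (4.3) yields (4.2).

In the second case of the proposition, $\Gamma=0$. Projecting the linear equation onto the nonzero modes removes $S$, and the last assertion of Lemma 5 removes it from (4.3). ∎

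## 5. An approximate solution

Fix $M$ and $\delta$ as above. Put
$$K=3M+22,\qquad T_*=KT\log(1/\nu),\qquad \Lambda=\nu^{-\theta},$$
where $\theta>0$ is a small absolute constant chosen below.

Let $\|g\|_{\mathcal H^n}=\|g(x+ty,y,z)\|_{H^n}$, with $n$ a large fixed integer. A frequency $\xi_0=(k,\eta_0,l)$ in these moving coordinates corresponds to the physical frequency $(k,\eta_0-kt,l)$. With $\lambda=\langle\xi_0\rangle$,
$$\lambda^{-1}\langle t\rangle\lesssim r(t)\lesssim\lambda\langle t\rangle\qquad(k\ne0). \tag{5.1}$$
Let $\Pi$ be the projection onto $|\xi_0|\le\Lambda$, and define
$$\begin{aligned}
\|q\|_{n,t}={}&\|(b,w^2,w^3)_0\|_{\mathcal H^n}+\langle t\rangle^{-1}\|w_0^1\|_{\mathcal H^n}\\
&+e^{t/T}\Big(\|(w^1,w^3)_{\ne}\|_{\mathcal H^n}+\langle t\rangle^{-1/2}\|(b,w^2)_{\ne}\|_{\mathcal H^n}\Big).
\end{aligned}$$

**Lemma 8.** There is an absolute integer $C_0$ such that, for $\theta=1/(12C_0+24)$ and small $\nu$, every solution of $\mathcal L_yf=0$ with $f=\Pi f$ satisfies
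$$\|f(t)\|_{n,t}\lesssim\|f(s)\|_{n+C_0,s}\qquad(0\le s\le t\le T_*).$$

*Proof.* We work at a fixed frequency $\xi_0$. If $k=0$, then $|(p,u^2,u^3)|$ is nonincreasing, and $|u^1(t)|\le|u^1(s)|+(t-s)|(p,u^2,u^3)(s)|$.

If $k>0$, use the identities of §2 with $U=y$ and $\sigma=0$. All operators are then multipliers, and $\nu r^2\le1$. Put $\tilde g=g[\tilde v]$ and $\mathbf z=(r\tilde h,\tilde a,\tilde g)$. By (2.5), (2.11), (5.1) and $|\mathbb Pe_2|=\kappa/r$, the three quantities
$$|\mathbf z|,\qquad |v|+r^{-1/2}|A|,\qquad |(u^1,u^3)|+\langle t\rangle^{-1/2}|(p,u^2)|$$
are comparable up to fixed powers of $\lambda$.

Up to errors $O(\nu r)f$ in the equation for $\mathbf z$, equations (2.6), (2.12) and (2.14) form the triangular system
$$\begin{aligned}
(\tfrac d{dt}+\nu r^2)(r^2\tilde h)&=0,\\
(\tfrac d{dt}+\tfrac\beta2\nu r^2-rJ)\tilde a&=O(kr^{-2})\tilde a+O(1)\tilde h,\\
(\tfrac d{dt}+\nu r^2)\tilde g&=-il\tilde h+O(\kappa^4r^{-7/2})\tilde a.
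\end{aligned}$$
We have
$$\int_s^t kr^{-2}\lesssim1,\qquad \frac{r(s)}{r(t)}+r(s)\int_s^tr^{-2}\lesssim\lambda^3,\qquad \int_s^tr^2\gtrsim(t-s)^3.$$
Solving the three equations in order bounds the propagator by $C\lambda^Ce^{-c\nu(t-s)^3}\lesssim\lambda^Ce^{-(t-s)/T}$.

The errors are bounded by $C\lambda^C\nu\langle t\rangle^{3/2}|\mathbf z|$. All exponents of $\lambda$ are absolute. If $C_0$ exceeds their sum, then $\Lambda^{C_0}\nu T_*^{5/2}\to0$, and Gronwall's inequality absorbs the errors. ∎

**Lemma 9.** If $q=\Pi q$, $t\le T_*$ and $\mathsf n=\|q\|_{n,t}\lesssim\nu$, then
$$\|\mathcal Q(q)\|_{n,t}\lesssim\Lambda^2\langle t\rangle^{3/2}\mathsf n^2.$$

*Proof.* The space $\mathcal H^n$ is an algebra. On $q$, the derivatives $\partial_x,\partial_z$ cost a factor $\Lambda$. The derivative $\partial_y$ costs $\Lambda$ on zero modes and $\Lambda\langle t\rangle$ on nonzero modes. For a component $g$ of $q$, therefore,
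$$\|w\cdot\nabla g_{\ne}\|_{\mathcal H^n}\lesssim\Lambda\langle t\rangle^{3/2}\mathsf n\|g_{\ne}\|_{\mathcal H^n},\qquad
\|w\cdot\nabla g_0\|_{\mathcal H^n}\lesssim\Lambda\langle t\rangle^{1/2}\mathsf n\|g_0\|_{\mathcal H^n}.$$
Also $\|\mathsf H(\rho)-b\|_{\mathcal H^{n+1}}\lesssim\Lambda^2\langle t\rangle\mathsf n^2$. The viscous term is $\lesssim\nu\Lambda^2\langle t\rangle^3\mathsf n^2$, and $\nu\langle t\rangle^{3/2}\le1$.

So the $w^1$ and $w^3$ components of $\mathcal Q$ are $\lesssim\Lambda^2\langle t\rangle^{3/2}\mathsf n^2$, and the $b$ and $w^2$ components are $\lesssim\Lambda^2\langle t\rangle^2\mathsf n^2$.

The only terms that need the larger bound are
$$\partial_y(bw^2),\qquad \partial_y\big(\tfrac12(w^2)^2+\mathsf H(\rho)-b\big).$$
On their $x$-averages $\partial_y$ costs no factor $\langle t\rangle$, so the zero modes obey the smaller bound.

Finally, each term of $\mathcal Q(q)_{\ne}=(\mathcal Q(q)-\mathcal Q(q_0))_{\ne}$ contains a nonzero-mode factor, which supplies $e^{-t/T}$. ∎

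Take $N=n+C_0$, and define $\bar q=(\bar b,\bar w)$ by
$$\mathcal L_y\bar q=\Pi\mathcal Q(\bar q),\qquad \bar q(0)=\Pi q(0).$$
In moving coordinates this is an ordinary differential equation in $\Pi L^2$. Duhamel's formula and Lemmas 8 and 9 give
$$\sup\|\bar q\|_{n,t}\lesssim\varepsilon+\Lambda^{C_0+2}T_*^{5/2}\sup\|\bar q\|_{n,t}^2.$$
Since $\nu\Lambda^{C_0+2}T_*^{5/2}=\nu^{1/12}(K|\log\nu|)^{5/2}\to0$, a continuity argument gives a solution on $[0,T_*]$ with
$$\|\bar q\|_{n,t}\lesssim\varepsilon,\qquad \|\mathcal Q(\bar q)\|_{n,t}\le\varepsilon/T_*. \tag{5.2}$$

The residual is $\mathcal N(\bar q)=(\Pi-1)\mathcal Q(\bar q)$. Fix an absolute $n\ge2M+10$ so large that, for small $\nu$,
$$\|q(0)-\bar q(0)\|_{H^3}+\sup_{t\le T_*}\|\mathcal N(\bar q)\|_{H^3}\le C\varepsilon T_*^3\Lambda^{3-n}\le\varepsilon\nu^{2K+4}. \tag{5.3}$$

**Lemma 10.** If $c_0$ is small, $\bar q$ is admissible on $[0,T_*]$.

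*Proof.* Take
$$U=y+\bar w_0^1,\quad \bar u=\bar w-\bar w_0^1e_1,\quad \bar\zeta=-\nabla\Delta^{-1}\bar b_{\ne},\quad \bar\omega=(\operatorname{curl}\bar w+\bar be_3)_{\ne}.$$
By (5.2), $\|\bar w_0^1\|_{H^n}\lesssim\varepsilon T_*$. The equation for $\bar w_0^1$ gives $\|\partial_tU\|_{H^M}\lesssim\varepsilon$. This proves (2.1).

For (4.1), use (5.1), (5.2), the embedding $\mathcal H^2\subset L^\infty$, and $\langle t\rangle^je^{-t/T}\lesssim T^j$. In the curl, $\partial_y$ acts only on $\bar w^1$ and $\bar w^3$. We obtain
$$|\nabla^j(\bar b,\bar u,\nabla\bar\zeta)|\lesssim\varepsilon T^{j+1/2},\quad |\nabla^j\bar\omega|\lesssim\varepsilon T^{j+1},\quad |\bar\zeta|\lesssim\varepsilon,\quad |\operatorname{curl}\bar u-\bar\omega|\lesssim\varepsilon T^{1/2}.$$

Let $D_y=\partial_t+y\partial_x$ and $(F^0,F)=\Pi\mathcal Q(\bar q)$. The density equation and (4.7) give
$$\begin{aligned}
\bar u-D_y\bar\zeta&=\bar u_0+\mathbb P\bar w_{\ne}+\nabla\Delta^{-1}F^0_{\ne}+[D_y,\nabla\Delta^{-1}]\bar b_{\ne},\\
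(D_y-\nu\Delta)\bar\omega&=\big((\operatorname{curl}\bar w\cdot e_2)e_1-\partial_z\bar w+\operatorname{curl}F+(F^0-\nu\Delta\bar b)e_3\big)_{\ne}.
\end{aligned}$$
The first right-hand side is $O(\varepsilon)$, because $|\mathbb Pe_2|=\kappa/r$ and the commutator has symbol $O(|k|r^{-2})$. The second is $O(\varepsilon T)$.

The remaining terms $\bar w_0^1\partial_x\bar\zeta$, $\nu\Delta\bar\zeta$ and $\bar w_0^1\partial_x\bar\omega$ are smaller. Since $\varepsilon\le c_0\nu$, (4.1) follows. ∎

## 6. Streaks

**Lemma 11.** Let $q$ be independent of $x$, with $\mathcal N(q)=S$ on $I$. Put $w^\perp=(w^2,w^3)$ and $s=M+2$. Suppose $\varepsilon/\nu$ is sufficiently small and
$$\|(b,w^\perp)(t_0)\|_{H^s}+\nu\|\nabla w^1(t_0)\|_{H^{s-1}}+\|S\|_{(L^1\cap L^\infty)(I;H^s)}\le\varepsilon.$$
Then, on $I$,
$$\|(b,w^\perp)\|_{H^s}+\nu\|\nabla w^1\|_{H^{s-1}}+\|\partial_tw^1\|_{H^M}\lesssim\varepsilon.$$
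Moreover, $\int_I(\nu\mathcal D_0+\nu^3\mathcal D_1)\,dt\lesssim\varepsilon^2$, where
$$\mathcal D_0=\|\nabla b\|_{H^{s-1}}^2+\|\nabla w^\perp\|_{H^s}^2,\qquad \mathcal D_1=\|\nabla^2w^1\|_{H^{s-1}}^2.$$

*Proof.* We argue by continuity, assuming $\|(b,w^\perp)\|_{H^s}\le c_1\nu$ for a small constant $c_1$, and $\|\nabla w^1\|_{H^{s-1}}\le1$.

The pair $(b,w^\perp)$ solves the two-dimensional system. Let
$$E_0=\int\Big(\rho|w^\perp|^2+2\int_1^\rho\mathsf H\Big)+\sum_{1\le|\alpha|\le s}\|\partial^\alpha(b,w^\perp)\|^2+c\nu\langle w^\perp,\nabla b\rangle_{H^{s-1}},$$
with $c$ small. Then $E_0\approx\|(b,w^\perp)\|_{H^s}^2$.

The first term is the physical energy and produces no nonlinear error. In the other terms, every nonlinear error is $\lesssim E_0^{1/2}\mathcal D_0$, after one integration by parts at top order. Hence
$$E_0'+c'\nu\mathcal D_0\lesssim E_0^{1/2}\|S\|_{H^s},\qquad\text{so}\qquad E_0+\nu\int\mathcal D_0\lesssim\varepsilon^2.$$

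For $U=y+w^1$ we have
$$(\partial_t+w^\perp\cdot\nabla)U=\nu\rho^{-1}\Delta U+S^1.$$
To estimate $U_y$, use the potential vorticity $\varpi=U_y/\rho-1$. Up to terms containing $S$,
$$\rho(\partial_t+w^\perp\cdot\nabla)\varpi=U_y\partial_zw^3-U_z\partial_yw^3+\nu\partial_y(\rho^{-1}\Delta U).$$

Poincaré's inequality in $z$ gives $\|U_z\|\lesssim\mathcal D_1^{1/2}$. In $\int\varpi U_y\partial_zw^3$, subtract the $z$-average of $w^3$ and integrate by parts in $z$. This gives
$$\Big|\int\varpi\,(U_y\partial_zw^3-U_z\partial_yw^3)\Big|\lesssim\mathcal D_0+(\mathcal D_0\mathcal D_1)^{1/2}.$$

Set
$$E_1=\int\rho\varpi^2+\|U_z\|^2+\sum_{2\le|\alpha|\le s}\|\partial^\alpha w^1\|^2.$$
The principal viscous contributions of the first two terms add up to $-2\nu\|\Delta U\|^2$. The last sum supplies the higher derivatives in $\mathcal D_1$. All remaining terms without $S$ are $\lesssim(\mathcal D_0\mathcal D_1)^{1/2}+c_1\nu\mathcal D_1$, since $\mathcal D_1$ controls $U_z$ and every derivative in that sum. Therefore
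$$E_1'+c'\nu\mathcal D_1\lesssim\nu^{-1}\mathcal D_0+E_1^{1/2}\|S\|_{H^s}.$$

It follows that $E_1+\nu\int\mathcal D_1\lesssim\varepsilon^2/\nu^2$. This closes the continuity argument. The equation gives the bound on $\partial_tw^1$. ∎

## 7. Proof of the theorems

**Proof of Theorem 1.** We may assume $\varepsilon>0$.

*The interval $[0,T_*]$.* Put $f=q-\bar q$. As long as $\|f\|_{H^3}\le\nu^2$, Proposition 7 applies by Lemma 10. Using (5.3), $e^{T_*/T}=\nu^{-K}$ and $\|f\|_{H^3}\lesssim\nu^{-3/2}|f|_3$, we get
$$\|f(t)\|_{H^3}\le C\nu^{-3/2}\nu^{-5/6}\nu^{-K}T^{1/2}\varepsilon\nu^{2K+4}\le\varepsilon\nu^K. \tag{7.1}$$
By continuity, the solution exists on $[0,T_*]$ and satisfies (7.1).

By (5.2) and (7.1), condition (3.2) holds. Corollary 6 and interpolation give
$$\|f_0\|_{H^{M+4}}^2\lesssim\|f_0\|\,\|f_0\|_{H^{2M+8}}\lesssim\varepsilon^2\nu^{K-M-6}.$$
The estimates of the theorem follow on $[0,T_*]$. At time $T_*$, the average $q_0$ satisfies the initial hypothesis of Lemma 11 with $C\varepsilon$ in place of $\varepsilon$, and
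$$\|q_{\ne}(T_*)\|_{H^3}\le\varepsilon\nu^{K-2}. \tag{7.2}$$

*Later times.* Consider the maximal interval $[T_*,t^*)$ on which the solution exists, (3.2) holds, and
$$\|q_{\ne}(t)\|_{H^3}\le\varepsilon\nu^{-5}e^{-t/T}. \tag{7.3}$$
Corollary 6 and interpolation give $\|q_{\ne}\|_{H^{M+4}}^2\lesssim\varepsilon^2\nu^{-M-11}e^{-t/T}$.

Let $S=\mathcal N(q)-\mathcal N(q_0)=-\mathcal N(q_0)$. This function is independent of $x$, and the part of $S$ linear in $q_{\ne}$ has zero average. So $S$ is the $x$-average of the quadratic Taylor remainder of $\mathcal N$ at $q_0$. The Moser estimates give
$$\|S\|_{H^{M+2}}\lesssim(1+\|\nabla q\|_{H^{M+3}})^2\|q_{\ne}\|_{H^{M+4}}^2\lesssim\varepsilon\nu^{-3M-20}e^{-t/T}.$$
Since $K=3M+22$, the norm of $S$ in $(L^1\cap L^\infty)([T_*,t^*);H^{M+2})$ is at most $\varepsilon$.

Lemma 11 therefore applies to $q_0$. For small $c_0$ it shows that $q_0$ is admissible, with $U=y+w_0^1$ and $\bar\zeta=\bar\omega=0$. Apply the second case of Proposition 7 to $f=q_{\ne}$. With (7.2), it gives
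$$\|q_{\ne}(t)\|_{H^3}\lesssim\nu^{-3/2-5/6}\varepsilon\nu^{K-2}e^{-(t-T_*)/T}=\varepsilon\nu^{-13/3}e^{-t/T}.$$
This strictly improves (7.3). Together with Lemma 11 it also strictly improves (3.2). Integrating the bound on $\partial_tw_0^1$ gives $\|w_0^1\|_{H^M}\lesssim\varepsilon\langle t\rangle$, so the $H^3$ norm stays finite. Hence $t^*=\infty$.

For $t\ge T_*$ we have $\nu^{-5}e^{-t/(2T)}\le1$, so all the stated estimates follow.

Finally, let $g=(b,w^2,w^3,\nabla w^1)_0$. By Lemma 11, $\|\nabla g\|^2$ is integrable in time. By the equations, its time derivative is bounded. So it tends to zero. Interpolation with the uniform $H^M$ bound gives $g\to0$ in $W^{1,\infty}$. ∎

**Proof of Theorem 2.** Fix a real $\chi\in C_c^\infty(\mathbb R\times\mathbb T)$ with $\partial_z\chi\not\equiv0$ and $\|\nabla\chi\|_{H^N}=1$. Take
$$b(0)=0,\qquad w(0)=\varepsilon(0,-\partial_z\chi,\partial_y\chi).$$
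The solution is independent of $x$. Lemma 11 gives $\|(b,w^\perp)\|_{H^{M+2}}\lesssim\varepsilon$ and $\|w^1\|_{H^M}\lesssim\varepsilon t$.

Put $\omega^1=\partial_yw^3-\partial_zw^2$. The equations imply $\|\partial_t\omega^1\|_{H^1}\lesssim\nu\varepsilon$. Since $\Delta w^2=\partial_y\operatorname{div}w^\perp-\partial_z\omega^1$, they also imply
$$\partial_t(\Delta w^1-\partial_yb)=\partial_z\omega^1+O_{L^2}(\nu\varepsilon\langle t\rangle).$$
Hence
$$\Delta w^1(t)=\varepsilon t\,\partial_z\Delta\chi+O_{L^2}(\varepsilon+\varepsilon\nu t^2).$$

Pair this with $\partial_z\Delta\chi$ at time $t=c_2/\nu$, with $c_2$ small and fixed. After decreasing $\nu_0$ if necessary, we get $|\langle\partial_zw^1,\Delta^2\chi\rangle|\gtrsim\varepsilon/\nu$. This proves the lower bound. ∎
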